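\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sA}{\mathsf A}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

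\title[Markov processes along H\"ormander vector fields]{Heat kernel estimates for Markov processes\\ along H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two-sided heat kernel estimates for symmetric Markov processes on a compact manifold that diffuse along some members of an arbitrary H\"ormander system and perform stable jumps along the flows of the others. Each vector field has its own order, and the coefficients are merely measurable. In the pure jump case the heat kernel is comparable to an explicit integral over paths with a bounded number of jumps. This gives Aronson's robustness principle without translation or scaling invariance. With diffusive directions the same holds after a dilation of time, up to an error of any prescribed polynomial order. For analytic fields, bounded jumps and rational orders below two, the heat kernel has the exact order $t^\beta|\log t|^j$ at every pair of points.
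\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns heat kernels of Markov processes whose admissible directions of motion vary from point to point. The model for our results is Aronson's theorem \cite{Aro}: uniformly elliptic measurable coefficients do not change the Gaussian shape of the heat kernel. Bass and Levin \cite{BL} and Chen and Kumagai \cite{CK} found the same robustness for isotropic stable jumps. Xu \cite{Xu} and Kassmann, Kim and Kumagai \cite{KKK} established it for jumps along the coordinate axes. Kang and Kassmann \cite{KK} treated processes that jump, with one common index $\alpha$, along some axes and diffuse along the others.

For diffusions, the coordinate directions can be replaced by any vector fields $Y_1,\dots,Y_d$ satisfying H\"ormander's condition. The heat kernel is then Gaussian with respect to the control distance \cite{JS,KS}. We prove the corresponding theorem for operators modelled on
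\begin{equation}\label{model}
-\sum_{i=1}^d(-Y_i^2)^{\alpha_i/2},\qquad 0<\alpha_i\le2 .
\end{equation}

When the flows do not commute, a long jump magnifies small displacements that precede it. Very short time intervals and very small jumps can therefore determine the size of the heat kernel. A change of coefficients alters the weight of each relevant jump by a constant factor. The main task is to show that boundedly many jumps are relevant, uniformly in time and in both endpoints.

\subsection*{Main results}
Let $M$ be a compact connected manifold without boundary, with a smooth positive measure $\rd x$. Let $Y_1,\dots,Y_d$ be smooth vector fields which, together with their iterated brackets, span every tangent space. No constant rank condition is imposed. Fix $\alpha_1,\dots,\alpha_d\in(0,2]$, not all equal to $2$.

A \emph{letter} is a pair $z=(i,\sigma)$ with $\sigma\in\R$. We set $xz=e^{\sigma Y_i}x$, $\sT_zf(x)=f(xz)$ and $|z|=|\sigma|^{\alpha_i}$. The letter is \emph{diffusive} if $\alpha_i=2$, and a \emph{jump} otherwise. Let $\nu$ be the measure on jumps given in direction $i$ by $|\sigma|^{-1-\alpha_i}\mathbf 1_{\{|\sigma|<\sigma_{\max}\}}\rd\sigma$. Here $\sigma_{\max}=1$; if the fields with $\alpha_i<2$ are divergence free, we also allow $\sigma_{\max}=\infty$. We consider the closure of the form
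\begin{equation}\label{form}
\cE(f,f)=\int_M\sum_{\alpha_i=\alpha_j=2}a_{ij}\,Y_if\,Y_jf\,\rd x+\frac12\int_M\int\big(f(xz)-f(x)\big)^2b(x,z)\,\nu(\rd z)\,\rd x
\end{equation}
on $C^\infty(M)$. The symmetric matrix $a$ and the function $b$ are measurable and satisfy $\Lambda^{-1}\le a,b\le\Lambda$. Let $P_t$ be the semigroup and $p_t(x,y)$ the heat kernel. The case $\sigma_{\max}=\infty$ includes \eqref{model}.

A \emph{word} is a finite sequence of letters $(i_j,\sigma_j)$, acting from left to right. Its \emph{length at scale $s$} is $\sum_j|\sigma_j|s^{-1/\alpha_{i_j}}$. Its \emph{diffusive length} is the sum of $|\sigma_j|$ over its diffusive letters. Let $d_s(x,y)$ be the infimum of the lengths at scale $s$ of words leading from $x$ to $y$, and put
\[
\varrho(x,y)=\inf\{s:d_s(x,y)\le1\},\qquad B(x,s)=\{y:\varrho(x,y)<s\},\qquad V(x,s)=|B(x,s)|.
\]
Since $\alpha_i\le2$, the function $\sqrt\varrho$ is a metric. Let $\Delta_s(x,y)\in[0,\infty]$ be the infimum of the diffusive lengths of words without jumps that lead from $x$ into $B(y,s)$. Define
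\[
U_s(x,y)=V(x,s)^{-1}\exp\big(-\Delta_s(x,y)^2/s\big).
\]
If all $\alpha_i<2$, this is the uniform density on $B(x,s)$. Identifying kernels with operators, we set
\begin{equation}\label{H}
H^{n,\lambda}_t=\sum_{l=0}^n\ \int\limits_{s_0+\dots+s_l=t}\ \int\limits_{|z_j|\ge s_{j-1}\vee s_j}U_{\lambda s_0}\sT_{z_1}U_{\lambda s_1}\cdots\sT_{z_l}U_{\lambda s_l}\prod_{j=1}^l\nu(\rd z_j)\,\rd s_j .
\end{equation}
This kernel involves only the flows and the balls.

\begin{theorem}\label{t:main}
For every $N\ge1$ there are $n\in\mathbb N$ and $\lambda,t_0,\Theta,C>0$, depending on $a,b$ only through $\Lambda$, such that
\begin{equation}\label{e:main}
C^{-1}H^{n,\lambda}_t(x,y)\le p_t(x,y)\le C\,H^{n,\lambda}_{\Theta t}(x,y)+Ct^N
\end{equation}
for $0<t\le t_0$ and almost all $x,y$. In particular, the heat kernels $p,p'$ of any two forms \eqref{form} satisfy $p_t\le C^2p'_{\Theta t}+Ct^N$ for small $t$.
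\end{theorem}

In the mixed case we do not describe the range in which $p_t$ is smaller than every power of $t$. For pure jump processes neither the remainder nor the time dilation is needed.

\begin{theorem}\label{t:jump}
Suppose that all $\alpha_i<2$. There is $n$ such that, for every sufficiently small $\lambda$,
\[
p_t(x,y)\asymp H_t^{n,\lambda}(x,y)\qquad\text{for all }x,y\in M\text{ and }0<t\le t_0 .
\]
The constants depend on $b$ only through $\Lambda$. In particular $p_t\asymp p'_t$ and $p_{2t}\asymp p_t$ for small $t$.
\end{theorem}

\subsection*{Consequences}
The bound on the number of jumps determines the small-time behaviour, however degenerate the chains of jumps from $x$ to $y$ may be.

\begin{theorem}\label{t:analytic}
Suppose that $M$ and the $Y_i$ are real analytic, that $\sigma_{\max}=1$, and that all $\alpha_i\in(0,2)$ are rational. For all $x,y\in M$ there are $\beta\in\mathbb Q$ and $j\in\mathbb N_0$, independent of $b$, such that $p_t(x,y)\asymp t^\beta|\log t|^j$ as $t\to0$. The constants may depend on $x,y$.
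\end{theorem}

\begin{remark*}
The relation $p_t(x,x)\asymp V(x,t)^{-1}$, valid for diffusions, can fail. On $(\R/2\pi\mathbb Z)^2$ take $Y_1=\partial_1$, $Y_2=(\sin x_1)^4\partial_2$, $\alpha_1=\alpha_2=\alpha$ and $x=(\frac12,0)$, so that $V(x,t)\asymp t^{2/\alpha}$. In \eqref{H} take $l=2$ and $s_0,s_2\asymp t^5$, with one jump into $\{|x_1|\le t^{1/\alpha}\}$ and one jump back. This gives $p_t(x,x)\ge c\,t^{10}\,t^{1/\alpha}\,t^{5/\alpha}\,t^{-10/\alpha}$. Hence $p_t(x,x)V(x,t)\to\infty$ if $\alpha<1/5$.
\end{remark*}

\subsection*{Notation}
The constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. Inequalities between operators are inequalities between their kernels, almost everywhere. Times and radii on $M$ are tacitly small. The Dirac mass at $g$ is written $[g]$.

\subsection*{Related results}
For coordinate fields with different orders, H\"older regularity is proved in \cite{ChKW}. Two-sided bounds for diagonal stochastic equations with H\"older coefficients are given in \cite{KR}. The closest noncommutative results concern groups. G{\l}owacki and Hebisch \cite{GH} proved upper bounds for stable densities on homogeneous groups. Return probabilities, near-diagonal bounds, limit theorems and comparisons of forms for walks with jumps along subgroups are obtained in \cite{SZ,CKSWZ1,CKSWZ2,SZh}. Small-time asymptotics at fixed points for jump processes with smooth coefficients, under non-degeneracy assumptions, go back to L\'eandre \cite{Lea}, Ishikawa \cite{Ish} and Picard \cite{Pic}.

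We use the nilpotent approximation of Rothschild and Stein \cite{RS}, the geometry of Nagel, Stein and Wainger \cite{NSW}, Meyer's decomposition \cite{Mey}, and the near-diagonal estimate of Grigor'yan, Hu and Hu \cite{GHH}. In Section~\ref{s:key}, polynomial divergence is used to gain invariance under a larger subgroup. This idea is borrowed from the theory of unipotent flows \cite{Rat}.

\subsection*{Organization of the article}
Section~\ref{s:near} introduces a model group and proves rough estimates. Section~\ref{s:lower} contains the lower bound. The upper bound is proved for the model group in Section~\ref{s:group} and for $M$ in Section~\ref{s:general}. It rests on a geometric statement, Proposition~\ref{p:key}, whose proof occupies Section~\ref{s:key}. Theorems~\ref{t:jump} and~\ref{t:analytic} are deduced in Section~\ref{s:end}.

\section{Near-diagonal estimates and auxiliary results}\label{s:near}

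In the free Lie algebra on $X_1,\dots,X_d$, give $X_i$ the weight $1/\alpha_i$. Fix $W\ge\max_i1/\alpha_i$ such that the brackets of the $Y_i$ of weight at most $W$ span every tangent space. Let $\fg$ be the quotient by all brackets of weight greater than $W$, and let $G$ be the corresponding simply connected nilpotent group. Euclidean notions on $G$ refer to exponential coordinates. The dilation $\delta_r$ multiplies elements of weight $w$ by $r^w$, and it multiplies Haar measure by $r^Q$.

The definitions of the introduction apply to $(G,X_1,\dots,X_d)$ with $\sigma_{\max}=\infty$. We identify $(i,\sigma)$ with $\exp(\sigma X_i)$ and write $\|g\|_s=d_s(e,g)$, $|g|=\varrho(e,g)$ and $B_G(s)=B(e,s)$. Let $\sqrt{\gamma(g)}$ be the infimum of the diffusive lengths of words with product $g$. The functions $\|\cdot\|_s$, $\sqrt{|\cdot|}$ and $\sqrt\gamma$ are subadditive, and
\[
|\delta_rg|=r|g|,\qquad\gamma(g)\le|g|,\qquad\|g\|_s\ge(|g|/s)^{1/2}\ \text{ if }|g|\ge s.
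\]

Identify $\fg$ with the span of the brackets of weight at most $W$. Substituting $Y_i$ for $X_i$ gives a linear map $\tau$ from $\fg$ to vector fields on $M$. Put $x\cdot g=e^{\tau(\log g)}x$. On a fixed small neighbourhood $O$ of $e$, the maps $g\mapsto x\cdot g$ are submersions, uniformly in $x$. For $F\ge0$ on $G$ define
\[
\sK[F]f(x)=\int_OF(g)f(x\cdot g)\,\rd g,\qquad\sA_r=\sK\big[\mathbf 1_{B_G(r)}/|B_G(r)|\big].
\]
The kernel of $\sK[F]$ is at most $C\sup F$, and its norms on $L^1$ and $L^\infty$ are at most $C\int F$. The operators $\sT_z$ are uniformly bounded on these two spaces.

Everything in Sections~\ref{s:near} and~\ref{s:lower} also holds for $M=G$, at all scales, with $O=G$ and $x\cdot g=xg$.

\begin{lemma}\label{l:lift}
There are $\theta\in(0,1]$ and a smooth map $(x,g,h)\mapsto\mu_x(g,h)\in G$, defined for $g,h\in O$, with the following properties.

(i) We have $(x\cdot g)\cdot h=x\cdot\mu_x(g,h)$ and $\mu_x(g,e)=\mu_x(e,g)=g$. As $r\to0$, $\delta_{1/r}\mu_x(\delta_rg,\delta_rh)\to gh$ in $C^1_{\rm loc}$, uniformly in $x$.

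(ii) Let $g_1,\dots,g_l$ be either a bounded number of elements of $B_G(r)$, or the letters of a word of length at most $1$ at scale $r$. Let $g$ be their product in $G$, and let $g'$ be their product under $\mu_x$, taken from left to right. Then $x\cdot g_1\cdots g_l=x\cdot g'$, and $g'-g=O(r^{W(1+\theta)})$ in the Euclidean sense. In particular $|g^{-1}g'|\le Cr^{1+\theta}$.
\end{lemma}

\begin{proof}
Choose $\theta$ so that every weight greater than $W$ is at least $W(1+\theta)$. For smooth $f$, the Taylor series of $f((x\cdot g)\cdot h)$ in $(g,h)$ is $e^{\tau(\log g)}e^{\tau(\log h)}f(x)$. By the Campbell--Hausdorff formula, it agrees with that of $f(x\cdot(gh))$ in all terms of weight at most $W$.

Apply the implicit function theorem along the orthogonal complement of the kernel of the differential of $g\mapsto x\cdot g$ at $e$. It gives a smooth map $S_x(g,y)$ with $x\cdot S_x(g,y)=y$ and $S_x(g,x\cdot g)=g$. Put $\mu_x(g,h)=S_x(gh,(x\cdot g)\cdot h)$. Then $\mu_x(g,h)-gh$ vanishes if $g=e$ or $h=e$, and its Taylor series contains only terms of weight at least $W(1+\theta)$. This proves (i).

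For $g,h\in B_G(Cr)$ the difference is $O(r^{W(1+\theta)})$. If $h$ is a letter $(i,\sigma)$, there is an additional factor $|\sigma|r^{-1/\alpha_i}$. Replacing the multiplications one at a time and adding the errors gives (ii).
\end{proof}

\begin{lemma}\label{l:balls}
(i) There are indices $i_1,\dots,i_l$ with the following property. If $\sigma$ is uniform in the unit ball of $\ell^1_l$, then the law of the point reached from $x$ by the word $(i_j,\sigma_jr^{1/\alpha_{i_j}})_{j\le l}$ dominates $c\,\sA_{cr}(x,\cdot)$. Every point of $x\cdot B_G(cr)$ is reached by such a word.

(ii) We have $x\cdot B_G(cr)\subset B(x,r)\subset x\cdot B_G(Cr)$ and $V(x,2r)\le CV(x,r)$.

(iii) The density of $\sA_r(x,\cdot)$ is at most $C/V(x,r)$. The density of $\sA_{Cr}(x,\cdot)$ is at least $c/V(x,r)$ on $B(x,r)$.
\end{lemma}

\begin{proof}
By the theorems of Chow and Sard, some map $\sigma\mapsto\prod_j\exp(\sigma_jX_{i_j})$ has a regular point. After appending the inverse word and dilating, this point lies in the open unit ball and has image $e$. Now (i) follows from the $C^1$ convergence in Lemma~\ref{l:lift}.

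The inclusions in (ii) follow from (i) and Lemma~\ref{l:lift}(ii). Cover $B_G(2Cr)$ by boundedly many right translates $B_G(cr/2)\,\delta_rg_j$. By Lemma~\ref{l:lift}(i), the sets $B(x,r)\cdot\delta_rg_j$ cover $B(x,2r)$. The maps $y\mapsto y\cdot g$ have bounded Jacobians, so $V$ is doubling.

For the same reason, $\int\sA_r(y,E)\,\rd y\asymp|E|$. Lemma~\ref{l:lift}(i) also gives $\sA_r(y,\cdot)\le C'\sA_{C'r}(x,\cdot)$ if $\varrho(x,y)\le Cr$. Therefore $V(x,r)\sA_r(x,E)\le C'\int\sA_{C'r}(y,E)\,\rd y\le C|E|$. For $E\subset B(x,r)$ we obtain $|E|\le C\int_{B(x,Cr)}\sA_r(y,E)\,\rd y\le CV(x,r)\sA_{C'r}(x,E)$.
\end{proof}

The next lemma converts compositions on $M$ into convolutions on $G$, and back.

\begin{lemma}\label{l:transfer}
Fix $l$. Let $F_0,\dots,F_l\ge0$ be supported in $B_G(r)$, and let $|z_1|,\dots,|z_l|\le r$. Put $F^*(g)=\sup\{F(g'):|g^{-1}g'|<Cr^{1+\theta}\}$. Then each of the operators
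\[
\sK[F_0]\sT_{z_1}\sK[F_1]\cdots\sT_{z_l}\sK[F_l]\qquad\text{and}\qquad\sK\big[F_0*[z_1]*F_1*\dots*[z_l]*F_l\big]
\]
is at most twice the other one with a single, arbitrarily chosen $F_j$ replaced by $F_j^*$.
\end{lemma}

\begin{proof}
Fix $x$ and all integration variables except $g_j$. Write the $\mu_x$-product of $g_0,z_1,\dots,g_l$ as the ordinary product with $g_j$ replaced by $h(g_j)$. By Lemma~\ref{l:lift}, $h$ is Euclidean $C^1$-close to the identity, and $|g_j^{-1}h(g_j)|<Cr^{1+\theta}$ on $B_G(2r)$. The image densities therefore satisfy $h_*F_j\le2F_j^*$ and $F_j\le2h_*F_j^*$.
\end{proof}

We turn to the process. Symmetrizing $b$ leaves $\cE$ unchanged and changes $\Lambda$ by a constant factor. So we assume that $b(x,z)\nu(\rd z)\rd x$ is invariant under $(x,z)\mapsto(xz,z^{-1})$. Put $b_z=b(\cdot,z)$ and $J_r=\int_{|z|>r}b_z\sT_z\,\nu(\rd z)$. This operator is symmetric, and $J_r1\le C/r$.

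Let $\cE^r(f,f)=\cE(f,f)+(f,J_rf)$. Its semigroup $P^r_t\le P_t$, with kernel $p_t^r$, describes the process killed at the first jump with $|z|>r$. We set $P^\infty_t=P_t$. For $0<\eta\le r\le\infty$, bounded perturbation theory gives
\begin{equation}\label{dyson}
P_t^r=\sum_{l\ge0}\ \int\limits_{s_0+\dots+s_l=t}\ \int\limits_{\eta<|z_j|\le r}P^\eta_{s_0}b_{z_1}\sT_{z_1}P^\eta_{s_1}\cdots b_{z_l}\sT_{z_l}P^\eta_{s_l}\prod_{j=1}^l\nu(\rd z_j)\,\rd s_j .
\end{equation}
Singling out the largest jump, we get
\begin{equation}\label{largest}
P_t^r=P_t^\eta+\int_0^t\int_{\eta<|z|\le r}P_s^{|z|}\,b_z\sT_z\,P_{t-s}^{|z|}\,\nu(\rd z)\,\rd s .
\end{equation}
Fix $D$ such that $V(x,r)\le C(r/s)^DV(x,s)$ for $s\le r$. On $G$ we take $D=Q$.

\begin{proposition}\label{p:near}
(i) The kernel $p_t$ has a continuous version, and $p_t\le Ct^{-D}$.

(ii) If $s\le cr$, then $p_s^r(x,y)\ge c/V(x,s)$ for $y\in B(x,cs)$. From quasi-every $x$, the killed process survives in $B(x,Cs)$ until time $s$ with probability at least $c$.
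\end{proposition}

\begin{proof}
Telescope along the word of Lemma~\ref{l:balls}(i). A diffusive letter is controlled by $|Y_if|^2$, and the average over a jump by the jump energy. For $s\le cr$ and any Borel set $E$, this gives
\begin{equation}\label{PI}
\int_E\int(f(y)-f(x))^2\sA_s(x,\rd y)\,\rd x\le Cs\,\cE^r_{E'}(f,f).
\end{equation}
The right side denotes the energy of the diffusion and of the jumps $|z|\le r$ within the $Cs$-neighbourhood $E'$ of $E$. By Lemma~\ref{l:balls}(iii), we obtain the Poincar\'e inequality on balls and the Nash inequality
\begin{equation}\label{nash}
\|f\|_2^2\le Cs\,\cE^r(f,f)+C\Big(\int|f|\,V(\cdot,s)^{-1/2}\Big)^2,\qquad s\le cr .
\end{equation}
Nash's argument yields $p_t\le Ct^{-D}$. For $B=B(x_0,Cs)$ and $t\in[s/2,s]$, it also bounds the Dirichlet kernel $p^B_t$ by $C/V(x_0,s)$.

We use the following form of the main theorem of \cite{GHH}, for the metric $\sqrt\varrho$ and quadratic scaling. Consider a regular Dirichlet form without killing on a space with doubling and reverse doubling. Suppose that the Poincar\'e inequality and the cutoff energy condition (ABB) hold, and that jumps from $x$ out of $B(x,s)$ have rate at most $C/s$. Then bounded semigroup solutions are locally H\"older continuous, and
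\[
p_s^B\ge c/V(x_0,s)\quad\text{on }B(x_0,cs)^2,\qquad B=B(x_0,Cs).
\]
Reverse doubling holds here by connectedness. The tail condition follows from $\varrho(x,xz)\le|z|$. The cutoff functions $(1-2d_s(\cdot,E))_+$ have energy density at most $C/s$, which implies (ABB). This proves (i).

By Duhamel's formula, killing at jumps $|z|>r$ decreases $P_s^B$ by at most $\int_0^sP_u^BJ_rP^B_{s-u}\,\rd u$. The kernel of this operator is at most $C(s/r)/V(x_0,s)$. So the lower bound persists if $s/r$ is small, and (ii) follows.
\end{proof}

For $t\le r$ let $I_{t,r}(x,y)$ be the infimum of $\ell_1^2/t+\ell_2$ over words from $x$ to $y$. Here $\ell_1$ is the diffusive length, and $\ell_2$ is the total length of the jumps at scale $r$. Then $d_r\le 1+2I_{t,r}$, and
\begin{equation}\label{subadd}
I_{s+s',r}(x,y)\le I_{s,r}(x,x')+I_{s',r}(x',y).
\end{equation}

\begin{proposition}\label{p:rough}
Let $t\le r$. Then $\int p_t^r(x,y)e^{cI_{t,r}(x,y)}\rd y\le C$. Moreover, there is $c_*\in(0,1)$, independent of $l$, such that
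\begin{equation}\label{rough}
P^r_{s_0}\sT_{z_1}\cdots\sT_{z_l}P^r_{s_l}(x,y)\le C_l\,(r/t)^D\,V(x,r)^{-1}e^{-c_*I_{t,r}(x,y)}
\end{equation}
whenever $s_0+\dots+s_l=t$ and all $|z_j|\le r$.
\end{proposition}

\begin{proof}
Consider the successive exits of the killed process from balls of radius $t/k$ centred at the previous exit point. By Proposition~\ref{p:near}(ii), each exit takes time at least $ct/k$ with conditional probability at least $c$. For $C$ large, $Ck$ exits therefore occur before time $t$ with probability at most $e^{-k}$. Each exit contributes at most $\sqrt{t/k}$ to $\ell_1$ and at most $2$ to $\ell_2$. Fewer than $Ck$ exits thus force $I_{t,r}\le C'k$. This proves the first claim.

Put $v=V(\cdot,r)^{-1/2}$. By doubling, $v(y)\le C(1+d_r(x,y))^Dv(x)$, so $P_s^rv\le Cv$ for $s\le r$. Nash's argument applied to \eqref{nash} now gives $\|P_t^rf\|_2\le C(r/t)^{D/2}\|fv\|_1$. Hence $p_t^r(x,y)\le C(r/t)^Dv(x)v(y)$.

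Write $P_t^r=P_{t/2}^rP_{t/2}^r$. By \eqref{subadd}, one half carries at least half of $I_{t,r}$. Using the exponential moment for that half and the pointwise bound for the other gives \eqref{rough} for $l=0$. For general $l$, distribute $e^{c_*I_{t,r}}$ over the factors by \eqref{subadd}, and apply the case $l=0$ to the longest time interval. The other weighted factors are bounded on $L^1$ and $L^\infty$, and they absorb the change of $v$.
\end{proof}

\section{Off-diagonal lower bound}\label{s:lower}

\begin{lemma}\label{l:leaf}
For every $\kappa\in(0,1]$ and every sufficiently small $\lambda$, we have $P_s^{\kappa s}\ge c\,U_{\lambda s}$.
\end{lemma}

\begin{proof}
Suppose that a word without jumps, of diffusive length $\ell$, leads from $x$ into $B(y,\lambda s)$. Reserve the time $c\kappa s$ for a last step. Divide the remaining time and the word into $k=\lceil C(\kappa^{-1}+\ell^2/s)\rceil$ equal parts. Proposition~\ref{p:near}(ii) applies between balls of radius $c's/k$ around consecutive division points. For small $\lambda$ it also applies to the last step. Chaining gives $p_s^{\kappa s}(x,y)\ge c^{k+1}/V(y,s)$, and doubling completes the proof.
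\end{proof}

\begin{theorem}\label{t:lower}
For every $n$ and every sufficiently small $\lambda$, we have $P_t\ge c\,H_t^{n,\lambda}$.
\end{theorem}

\begin{proof}
Let $\kappa=1/(n+2)$. By Lemma~\ref{l:leaf}, we may replace $U_{\lambda s_j}$ by $P_{s_j}^{\kappa s_j}$ and $\sT_z$ by $b_z\sT_z$ in \eqref{H}. Restrict to $s_j\ge\eta/\kappa$ and expand each factor by \eqref{dyson}. The result is the expansion \eqref{dyson} of $P_t$, with each sequence of jumps counted once for each admissible marking. A marking is admissible if it has at most $n$ marked jumps, each marked jump is at least as large as the two adjacent time gaps, and each unmarked jump in a gap of length $s$ has size at most $\kappa s$.

There is at most one such marking. Otherwise a gap of one marking, of length $s$, contains points of another. They cut it into at most $n+1$ pieces. One of these points is then a jump of size at least $s/(n+1)>\kappa s$, a contradiction. Let $\eta\to0$.
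\end{proof}

On $G$, a \emph{window} is a pair $w=(t,g)$ of a duration and a displacement. We put
\[
R(w)=2+|g|/t,\qquad\Gamma(w)=\gamma(g)/t\le R(w).
\]

\begin{lemma}\label{l:poly}
There are $n_1$ and $A\ge1$, depending only on $G$, such that for every $\lambda>0$ the kernel \eqref{H} on $G$ satisfies
\[
H_t^{n_1,\lambda}(e,g)\ge c_\lambda t^{-Q}R^{-A}e^{-A\Gamma/\lambda}.
\]
This remains true if only jumps with $|z|\le tR^A$ are allowed.
\end{lemma}

\begin{proof}
By scaling, let $t=1$. Take a word for $g$ of diffusive length at most $\sqrt\Gamma+1$, and let $g_0$ be the product of its diffusive letters. Then $|g_0^{-1}g|\le CR$. The element $g_0^{-1}g$ lies in the group generated by the subgroups $h\exp(\R X_i)h^{-1}$, where $\alpha_i<2$ and $h$ is a product of diffusive letters. Finitely many of these subgroups generate it.

In a stratified group, every element is a product of boundedly many elements of the generating one-parameter subgroups, with parameters bounded by a multiple of its homogeneous norm \cite[Lemma 1.40]{FS}. We apply this in a free nilpotent cover. It gives $g=g_0h_0z_1h_1\cdots z_lh_l$, where $l$ is bounded, the $h_j$ belong to a fixed finite set of products of diffusive letters, and $|z_j|\le R^C$. Writing each jump as a difference of two longer ones, we may assume $|z_j|\ge2$.

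In \eqref{H} keep only $s_j\ge1/(2l+2)$. Let the jumps, and all increments between them except the last, vary within distance $c_\lambda R^{-C'}$ of these values. Since the group law is polynomial, the last increment stays close to $h_l$ if $C'$ is large. The first factor $U$ is at least $c_\lambda e^{-C\Gamma/\lambda}$, and the others are at least $c_\lambda$.
\end{proof}

\section{Off-diagonal upper bound}\label{s:upper}

We first state the geometric tool. Let $\dist$ be a left-invariant Riemannian distance on $G$, and put $\la g\ra=\dist(e,g)$. The quantities $2+\la g\ra$, $2+|g|$ and $2+|\log g|$ are bounded by powers of each other. For a jump $z=(i,\sigma)$ put $z^u=(i,u\sigma)$ and $\alpha(z)=\alpha_i$.

The proposition concerns a product of many jumps at widely separated scales. It says that if we allow the jumps to shrink and relax the endpoint by a fixed power of $T$, we gain an arbitrary power of $T$.

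\begin{proposition}\label{p:key}
There is $K\ge1$, depending only on $G$, such that for every $N\in\mathbb N$ there are $n$ and $C$ with the following property. Let $z_1,\dots,z_n$ be jumps, let $y_1,\dots,y_n\in G$, and let $L_1,\dots,L_{n+1}\ge C$ satisfy
\[
\sup_{0\le u\le3}\la z_j^uy_j\ra\le L_j,\qquad T_j:=L_{j+1}^K\le L_j\qquad(1\le j\le n).
\]
Put $\Phi(u)=z_1^{u_1}y_1\cdots z_n^{u_n}y_n$ and $\pi(\rd u)=\prod_iu_i^{-1-\alpha(z_i)}\rd u_i$. Then for every closed $E\subset G$,
\[
\pi\{u\in[1,2]^n:\Phi(u)\in E\}\le C\sum_{j=1}^nT_j^{-N}\,\pi\{u\in\Omega_j:\dist(\Phi(u),E)\le T_j^K\},
\]
where $\Omega_j=\prod_{i\le j}[T_j^{-1/\alpha(z_i)},3]\times[1,2]^{n-j}$.
\end{proposition}

We shall repeatedly split time intervals at jumps. A \emph{splitting tree} of duration $t$ is a finite binary tree with a duration $t_v$ at each vertex and a jump $z_v$, $|z_v|>t_v$, at each inner vertex. The root has duration $t$, and the children $v0,v1$ of $v$ satisfy $t_{v0}+t_{v1}=t_v$. Put $\kappa_v=|z_v|/(t_{v0}\wedge t_{v1})>1$. Since $\nu(|z|>r)\le C/r$, every fixed shape satisfies
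\begin{equation}\label{tree}
\int\prod_{v\text{ inner}}\kappa_v^{1/2}\,\nu(\rd z_v)\,\rd t_{v0}\le C,\qquad\qquad\frac t{\min_vt_v}\le\prod_{v\text{ inner}}\kappa_v .
\end{equation}
Multiplicative constants below may depend on the depth of the trees. The named exponents do not.

Let $c_0=c_*/100$, with $c_*$ from Proposition~\ref{p:rough} on $M$. For $t\le r$ define
\[
\omega_{t,r}(g)=\exp\big(-c_0\|g\|_r-c_0\gamma(g)/t\big).
\]
This weight increases with $r$, and
\begin{equation}\label{omega}
\omega_{s,r}(g)\,\omega_{s',r}(g')\le C\omega_{s+s',r}(gzg')\qquad\text{for jumps with }|z|\le r .
\end{equation}

\subsection{The case of the model group}\label{s:group}
Let $q_t(x^{-1}y)$ be the heat kernel on $G$ with $a$ and $b$ equal to the same large constant. We write $q(w)=q_t(g)$. Changing this constant rescales time. By Theorem~\ref{t:lower} and Lemma~\ref{l:poly}, we can fix it so that the lower bound in
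\begin{equation}\label{qrough}
ct^{-Q}R^{-A}e^{-c_0\Gamma/2}\le q(w)\le Ct^{-Q}e^{-c_1\Gamma}
\end{equation}
holds. For the upper bound, let $r\to\infty$ in the first claim of Proposition~\ref{p:rough}. This gives $\int q_te^{c\Gamma}\le C$, and we use $q_t=q_{t/2}*q_{t/2}$. The same identity and the bound $\|f(\cdot\,h)-f\|_2^2\le C|h|\cE(f,f)$, which follows from \eqref{PI}, give
\begin{equation}\label{holder}
|q_t(gh)-q_t(g)|\le Ct^{-Q}(|h|/t)^{1/2}.
\end{equation}

Put $K_0=2A/(c_0\wedge c_1)$, $A_1=A(1+K_0)$ and $S(w)=Re^\Gamma$. Let $R_0$ be any sufficiently large constant. A window is \emph{active} if $R\ge R_0$ and $\Gamma\le K_0\log R$. We always have $q(w)\ge ct^{-Q}S^{-A}$, and $q(w)\ge ct^{-Q}R^{-A_1}$ if $w$ is active.

A function on $G$ is \emph{$t$-bounded} if its integral is at most $C$ and its supremum is at most $Ct^{-Q}$. A convolution of boundedly many Dirac masses and $t_v$-bounded functions is $\sum_vt_v$-bounded. For $r\ge t$ let
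\[
\sM_k^r(t,\cdot)=\int_{s_0+\dots+s_k=t}\int_{|z_j|>r}q_{s_0}*[z_1]*\dots*[z_k]*q_{s_k}\prod_{j=1}^k\nu(\rd z_j)\,\rd s_j .
\]

\begin{lemma}\label{l:onejump}
(i) The function $(er/t)^k\sM_k^r(t,\cdot)$ is $t$-bounded, uniformly in $k$, and $\sM_1^r\le kq+\sM_k^r$. Consequently
\begin{equation}\label{count}
\sM_1^r(w)\le C\Big(1+\frac{\log S(w)}{\log(er/t)}\Big)q(w).
\end{equation}
(ii) The function $q_tR^{1/4}$ is $t$-bounded.

(iii) If $w$ is active, then $\sM_1^{t\sqrt R}(w)\asymp q(w)$.
\end{lemma}

\begin{proof}
The integral of $\sM_k^r$ is at most $(Ct/r)^k/k!$. Its supremum is at most $C((k+1)/t)^Q$ times this number. By \eqref{dyson}, $\sM_k^r$ counts a path with $l$ jumps larger than $r$ exactly $\binom lk$ times, and $l\le k+\binom lk$. All these kernels are continuous, so the inequality holds everywhere. Taking $k=\lceil A\log S/\log(er/t)\rceil$ gives \eqref{count}.

On the set $\rho\le R<2\rho$ take $r\asymp t\sqrt\rho$. The kernel $q$ is at most $\sM_1^r$ plus the kernel killed at level $r$. By \eqref{rough}, the latter is at most $Ct^{-Q}\exp(-c\rho^{1/4})$ on this set. Summing over dyadic $\rho$ gives (ii). For active $w$ the killed kernel is at most $q(w)/2$, and (iii) follows with \eqref{count}.
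\end{proof}

Starting from a window, we now build a random splitting tree. An inactive window is a leaf. An active window $(t,g)$ splits into $(s,g_0)$, a jump $z$ and $(t-s,g_1)$, where $g_0zg_1=g$. The law of the split is proportional to
\[
q_s(g_0)\,q_{t-s}(z^{-1}g_0^{-1}g)\,\mathbf 1_{\{|z|>t\sqrt R\}}\,\rd s\,\rd g_0\,\nu(\rd z),
\]
and the children continue independently. By Lemma~\ref{l:onejump}(iii), the normalizing constants telescope. Thus any fixed initial part of the tree has a density comparable to $q(w)^{-1}\prod_{v\text{ leaf}}q(w_v)$ on its support. For an active root, \eqref{tree} and Lemma~\ref{l:onejump}(ii) give
\begin{equation}\label{moment}
\bE\Big[\prod_{v\text{ inner}}\kappa_v^{1/2}\prod_{v\text{ leaf}}R_v^{1/4};\ \text{this part occurs}\Big]\le\frac{Ct^{-Q}}{q(w)}\le CR(w)^{A_1}.
\end{equation}

After a fixed number of generations, the size of the root no longer matters.

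\begin{proposition}\label{p:tail}
There is $m$, independent of $R_0$, such that for every root window, every vertex $v$ of generation $m$ and every $\rho\ge2$,
\[
\bP(v\text{ is active},\ \rho\le R_v<2\rho)\le C\rho^{-1/8}.
\]
\end{proposition}

\begin{proof}
We may assume that $\rho$ is large in terms of $m$, which is chosen below. Let $w_a=(t_a,g_a)$, $0\le a\le m$, be the windows along the branch to $v$. The window $w_a$ splits into $w_{a+1}$, a jump $z_a$ and a sibling $w_a'=(t_a-t_{a+1},g_a')$. By the symmetry $g\mapsto g^{-1}$, we may assume that at least half of the steps are \emph{left steps}, meaning that $g_a=g_a'z_ag_{a+1}$.

\emph{Step 1: the scales are widely separated.} Put $Z_a=\rho\prod_{a\le b<m}\kappa_b$ and $A_2=8A_1$. On the event in question, \eqref{moment} applied to $w_a$ bounds the expectation of $Z_a^{1/4}R_a^{-A_1}$. If $Z_a>R_a^{A_2}$, this variable exceeds $\rho^{1/8}$. It therefore suffices to bound the part $\cR$ of the event on which $Z_a\le R_a^{A_2}$ for all $a<m$.

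Since $R_a\le(|z_a|/t_a)^2\le\kappa_a^2$, on $\cR$ we have
\begin{equation}\label{lac}
Z_{a+1}\le Z_a^{1-1/(2A_2)},\qquad|z_a|/t_a\ge Z_a^{1/(2A_2)}.
\end{equation}
The definitions also give
\begin{equation}\label{sizes}
t_a,\,|z_a|,\,|g_a|,\,|g_a'|\le Ct_mZ_a^3,\qquad\Gamma(w_a)\le2K_0\log Z_a .
\end{equation}
A \emph{configuration} is a list $(t_{a+1},z_a,g'_a)_{a<m}$. Together with the root, it determines every $w_a$. Put $\mathfrak m=\prod_{a<m}q(w_a')\,\rd t_{a+1}\,\nu(\rd z_a)\,\rd g_a'$. Then
\begin{equation}\label{start}
q(w_0)\,\bP(\cR)\le C\int_\cR t_m^{-Q}\,\rd\mathfrak m .
\end{equation}

\emph{Step 2: changing the jump lengths.} Let $N$ be an exponent to be chosen, and let $n$ be given by Proposition~\ref{p:key}. Given $k$, take $m=2(n+1)k$. We can then select left steps $a_1<\dots<a_n$ with $a_{j+1}-a_j\ge k$, where $a_{n+1}=m$.

Write $z_{a_j}=\bar z_j^{\,u_j}$, where the parameter $\sigma$ of $\bar z_j$ lies in $\pm2^{\mathbb Z}$ and $u_j\in[1,2)$. A \emph{cell} is obtained by fixing everything except $u$. On a cell, and on its extension to all $u\in(0,\infty)^n$, the measure $\mathfrak m$ is proportional to $\pi$.

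Fix a cell that meets $\cR$, take the $Z_a$ from one of its points in $\cR$, and dilate so that $t_m=1$. Then $g_0=y_0\Phi(u)g_m(u)y_*$, where $\Phi(u)=\prod_j\bar z_j^{\,u_j}y_j$ and the elements $y_j,y_*$ do not depend on $u$. By \eqref{sizes}, we can take $L_j=Z_{a_j}^{C_2}$ with $C_2$ depending only on $G$. By \eqref{lac}, we can fix $k$ so that
\[
\rho\le T_j=L_{j+1}^K\le Z_{a_j}^{1/(8A_2)}\le L_j .
\]
Apply Proposition~\ref{p:key} to $E=\{y_0^{-1}g_0y_*^{-1}h^{-1}:|h|\le2\rho\}$, so that $\Phi(u)\in E$ exactly when $|g_m(u)|\le2\rho$.

Consider a configuration counted in the $j$th term on the right, and round $T_j$ up to a power of two, $T$. We have $|g_m(u)|\le T^C$ with $C$ depending only on $G$. No $\Gamma(w_a)$ has changed, since $\gamma$ is constant on the cosets of the normal subgroup generated by the jumps. Hence
\begin{equation}\label{S1}
S(w_m)\le T^{C_3},\qquad\text{with $C_3$ independent of $N$ and $m$.}
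\end{equation}
For $a<m$, the element $g_a(u)$ is a product of $g_m(u)$ and of jumps and siblings with index at least $a$. So $\log S(w_a)\le C(\log Z_a+\log T)$. The size of $z_{a_i}$ has decreased at most by the factor $4T_i$. By \eqref{lac}, we still have $|z_a|/t_a\ge Z_a^{1/(4A_2)}$ for every $a$. Therefore
\begin{equation}\label{S2}
|z_a|>t_a,\qquad\log S(w_a)\le C\log T\cdot\log(e|z_a|/t_a)\qquad(a<m).
\end{equation}

\emph{Step 3: summation.} Let $\cS_T$ be the set of all configurations that satisfy \eqref{S1} and \eqref{S2}. For given $T$, each configuration arises from at most $C(\log T)^n$ cells. On $\cS_T$ we have $t_m^{-Q}\le CT^{AC_3}q(w_m)$. Integrating over the cells in \eqref{start} gives
\[
q(w_0)\,\bP(\cR)\le C\sum_{T\ge\rho\text{ dyadic}}T^{AC_3-N}(\log T)^n\int_{\cS_T}q(w_m)\,\rd\mathfrak m .
\]
Integrate the splits in the order $a=m-1,\dots,0$. By \eqref{S2} and \eqref{count}, each integration replaces $q(w_{a+1})$ by at most $C(\log T)\,q(w_a)$. Choosing $N\ge AC_3+1$ yields $\bP(\cR)\le C\rho^{-1/2}$.
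\end{proof}

We need two consequences of this proposition.

\begin{lemma}\label{l:explicit}
There are $n_2$ and $C_4$ such that, for all $\lambda>0$ and $\Theta\ge1\vee(C_4/\lambda)$, we have $q_t(g)\le CH_{\Theta t}^{n_2,\lambda}(e,g)$ on $G$. This remains true if only jumps with $|z|\le CtR^{C_4}$ are allowed. If all $\alpha_i<2$, one can take $\Theta=1$.
\end{lemma}

\begin{proof}
Suppose first that $R$ is bounded or that $\Gamma>K_0\log R$. Then \eqref{qrough}, the choice of $K_0$ and Lemma~\ref{l:poly} give
\[
q(w)\le Ct^{-Q}R^{-A}e^{-c_1\Gamma/2}\le CH_{\Theta t}^{n_1,\lambda}(e,g).
\]
In general, take $R_0\ge\Theta^2$ and cut the random tree at generation $m$. By Proposition~\ref{p:tail} and \eqref{moment}, the following holds with probability at least $1/2$: every leaf is of the kind just treated, and all $\kappa_v$ and $R_v$ are at most $CR(w)^{4A_1}$. Hence $q(w)$ is at most $C$ times the integral of $\prod_{v\text{ leaf}}q(w_v)$ over such trees. Insert the bound for the leaves. Since $|z_v|\ge\Theta t_v$, the resulting integrals are parts of \eqref{H} at time $\Theta t$, with $n_2=2^m(n_1+1)$.
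\end{proof}

\begin{lemma}\label{l:F}
Let $\eta=2^{-m}/16$. For $t\le r$ define $F^0_{t,r}=q_tR^\eta\omega_{t,r}$ and
\[
F^{j+1}_{t,r}=q_t\omega_{t,r}+\int_0^t\int_{t<|z|\le r}F^j_{s,|z|}*[z]*F^j_{t-s,|z|}\,\nu(\rd z)\,\rd s .
\]
Then $F^m_{t,r}\le Ct^{-Q}\omega_{t,r}$ and $F^m_{t,r}\le Cq_t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:onejump}(ii), \eqref{omega} and induction, $F^j_{t,r}/\omega_{t,r}$ is $t$-bounded. This is the first claim.

Put $\varphi_j(w)=\sup_rF^j_{t,r}(g)/q(w)$. For inactive $w$, the bound just proved and \eqref{qrough} give $\varphi_j(w)\le C$. For active $w$, the jumps $|z|\le t\sqrt R$ contribute at most $Ct^{-Q}\exp(-cR^{1/4})\le Cq(w)$ to $F^{j+1}$. By Lemma~\ref{l:onejump}(iii), it follows that $\varphi_{j+1}(w)\le C+C\,\bE[\varphi_j(w_0)\varphi_j(w_1)]$, where $w_0,w_1$ are the children. Since $\varphi_0\le R^\eta$, iteration gives
\[
\varphi_m(w)\le C+C\sum_{v\text{ of generation }m}\bE\big[R_v^{1/16};\ v\text{ is active}\big].
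\]
This is bounded by Proposition~\ref{p:tail}.
\end{proof}

\subsection{The general case}\label{s:general}
We return to $M$. For operators depending on a small time $t$, we write $X\lesssim X'$ if $X\le CX'$ up to a kernel that is $O(t^k)$ for every $k$. Such errors are preserved under composition with operators whose $L^1$ and $L^\infty$ norms are at most a fixed power of $1/t$.

Put $\eps_0=\theta/(16A)$ and $D_1=D+A$. For $|g|\le t^{1-2\eps_0}$, the errors in Lemmas~\ref{l:lift} and~\ref{l:transfer} have size at most $t^{1+\theta/2}$. By \eqref{qrough} we have
\begin{equation}\label{floor}
t^{-Q}\omega_{t,r}\le CR^Aq_te^{-c_0\|g\|_r}\le C(r/t)^Aq_t .
\end{equation}

\begin{lemma}\label{l:pull}
Let $t\le r\le t^{1-\eps_0}$.

(i) Every product in \eqref{rough}, in particular $P_t^r$, is $\lesssim(r/t)^{D_1}\sK[q_t\omega_{t,r}^4]$.

(ii) Consider a composition of boundedly many operators $\sK[q_{t_v}R^\eta\omega_{t_v,r_v}^{k+1}]$, separated by jumps of size at most $r$. Suppose that $k\ge1$, $0\le\eta\le1$, $\sum_vt_v=t$, $t_v\ge t^2$ and $t_v\le r_v\le r$. Then the composition is $\lesssim\sK[F]$, where $F$ is the corresponding convolution of the functions $q_{t_v}R^\eta\omega_{t_v,r_v}^k$ and the jumps.
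\end{lemma}

\begin{proof}
(i) Points $y$ with $I:=I_{t,r}(x,y)>(\log t)^2$ contribute only an error term. For any other $y$, take a nearly optimal word from $x$ to $y$, and let $g$ be its product in $G$. By Lemma~\ref{l:lift}, $y=x\cdot g'$ with $|g^{-1}g'|\le t$. The map $\mu_x(g',\cdot)$ sends $B_G(Ct)$ into $gB_G(C't)$, where $\omega_{t,r}^5\ge ce^{-20c_0I}$. Hence
\[
\sK[t^{-Q}\omega_{t,r}^5](x,\cdot)\ge ce^{-20c_0I}\sA_{Ct}(y,\cdot).
\]
On $B(y,t)$ the right side has density at least $ce^{-20c_0I}/V(y,r)$, and $I_{t,r}(x,\cdot)\ge I/2-C$ there. Compare with \eqref{rough} using doubling, and apply \eqref{floor}.

(ii) Cutting all functions off outside $B_G(t^{1-2\eps_0})$ produces only error terms. Apply Lemma~\ref{l:transfer}, with the star on the factor of longest duration $s\asymp t$. Perturbations of size $t^{1+\theta/2}$ change $R$ and $\omega$ by bounded factors. By \eqref{holder}, they change $q_s$ by at most $Cs^{-Q}t^{\theta/4}$. Since $R^A\le Ct^{-\theta/4}$, the first inequality in \eqref{floor} shows that this error, multiplied by one factor $\omega$, is at most $Cq_s$.
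\end{proof}

The next step reduces the polynomial loss in (i) to an arbitrarily small power of the displacement.

\begin{lemma}\label{l:improve}
There is $\eps_1\in(0,\eps_0]$ such that for every $\eta\in(0,1)$,
\[
P_t^r\lesssim\sK[q_tR^\eta\omega_{t,r}^2]\qquad\text{whenever }t\le r\le t^{1-\eps_1}.
\]
\end{lemma}

\begin{proof}
Put $D_2=2D_1+2$ and $\eps_1=\eps_0/(D_2+1)$. Lemma~\ref{l:pull}(i) covers $r<2t$. By dyadic summation it suffices to bound $P_t^r-P_t^{r/2}$, for $\rho=r/t\ge2$, with an extra factor $\rho^{-c}$.

Expand this difference by \eqref{largest} to depth $l$. An interval is split at its largest jump whenever that jump exceeds its duration. We obtain an integral over splitting trees whose root jump is larger than $r/2$. By \eqref{tree} and Lemma~\ref{l:pull}(i), the trees with $\prod_v\kappa_v>\rho^{D_2}$ contribute
\[
\lesssim\rho^{D_1-D_2/2}\sK[q_t\omega_{t,r}^4]=\rho^{-1}\sK[q_t\omega_{t,r}^4].
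\]

In the remaining trees, all durations are at least $t\rho^{-D_2}$. Moreover, there is a generation $j\in\{1,\dots,l-1\}$ in which the product of the $\kappa_v$ is at most $\rho^{D_2/(l-1)}$. Cut the tree there. For each resulting leaf, let $2^{k_v}t_v$, $k_v\ge0$, be the least dyadic bound for its jumps. Then $\prod_v2^{k_v}\le C\rho^{D_2/(l-1)}$, and there are at most $C(\log2\rho)^{2^l}$ choices for the $k_v$.

Summing over everything below a leaf gives at most $P_{t_v}^{r\wedge2^{k_v}t_v}$. By the choice of $\eps_1$, Lemma~\ref{l:pull}(i) applies to this operator. Then Lemma~\ref{l:pull}(ii) and \eqref{omega} bound the contribution of these trees by
\begin{equation}\label{mid}
C\rho^{D_1D_2/(l-1)}(\log2\rho)^{2^l}\,\sK[\omega_{t,r}^3\Sigma].
\end{equation}
Here $\Sigma$ is the integral, over splitting trees of depth less than $l$ with root jump larger than $r/2$, of the convolution of the leaf kernels $q_{t_v}$ and the jumps.

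The constraint on the root gives $\Sigma\le Ct^{-Q}/\rho$. For a second bound, collapse the tree from below, using $\sM_1^{t_v}\le kq+\sM_k^{t_v}$ at each inner vertex. Every term that contains $\sM_k$ gains the factor $e^{-k}$, so $\Sigma\le Ck^{2^l}(q_t+e^{-k}t^{-Q})$. Take $k=\lceil A\log2\rho\rceil$. By \eqref{floor},
\[
\omega_{t,r}\Sigma\le Cq_t\min\{(\log2\rho)^{2^l},R^A/\rho\}\le Cq_t(\log2\rho)^{2^l}R^\eta\rho^{-\eta/A}.
\]
Insert this in \eqref{mid}, and choose $l$ with $D_1D_2/(l-1)\le\eta/(2A)$.
\end{proof}

\begin{proposition}\label{p:micro}
There is $\eps>0$ such that, for every $\lambda>0$ and all sufficiently large $\Theta$,
\[
P_t^{\,t^{1-\eps}}\lesssim H_{\Theta t}^{n_2,\lambda}.
\]
If all $\alpha_i<2$, one can take $\Theta=1$.
\end{proposition}

\begin{proof}
Let $r=t^{1-\eps}$, where $\eps\le\eps_1/(4D_1+2)$ and $4C_4\eps\le\eps_0$. Expand $P_t^r$ as in the preceding proof, now to depth $m$. By \eqref{tree}, the trees with a duration below $t^{1+\eps_1/2}$ have total weight at most $Ct^{\eps_1/4}$. By Lemma~\ref{l:pull}(i), they contribute $\lesssim\sK[q_t\omega_{t,r}]$.

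In the other trees, Lemma~\ref{l:improve} applies to the leaves of generation $m$, with $\eta$ from Lemma~\ref{l:F}. Lemma~\ref{l:pull}(i) applies to the earlier leaves $P_{t_v}^{t_v}$. Lemmas~\ref{l:pull}(ii) and~\ref{l:F} now give
\[
P_t^r\lesssim\sK[F^m_{t,r}]\lesssim\sK\big[q_t\mathbf 1_{B_G(t^{1-2\eps})}\big].
\]

Apply Lemma~\ref{l:explicit} with $\lambda'=c\lambda$. Only jumps of size at most $t^{1-\eps_0}$ are needed. Cut the kernels $U^G_s:=U_s(e,\cdot)$ of the group off outside $B_G(t^{1-\eps_0})$, which produces only error terms. By Lemma~\ref{l:transfer}, we may replace the convolutions by compositions of the operators $\sK[U_s^G]$ and $\sT_z$. For the longest factor we use $(U_s^G)^*\le CU^G_{4s}$.

It remains to check that $\sK[U_s^G]\lesssim U_{Cs}$. For $1\le j\le|\log s|+1$ let $E_j=\{g:\Delta_s(e,g)<j\sqrt s\}$. By Lemmas~\ref{l:lift} and~\ref{l:balls}(ii), we have $\Delta_{Cs}(x,x\cdot g)\le j\sqrt s$ on $E_j$. Since $E_j\subset B_G(4j^2s)$, Lemma~\ref{l:balls}(iii) bounds the kernel of $\sK[s^{-Q}\mathbf 1_{E_j}]$ by $Cj^{2Q}/V(x,s)$. Sum these bounds with the weights $e^{-(j-1)^2}$. Outside the sets $E_j$, the function $U_s^G$ is smaller than every power of $s$.
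\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $l>(N+D)/\eps$ be an integer and put $n=2^l(n_2+1)$. Choose $\lambda$ by Theorem~\ref{t:lower}, which gives the lower bound. Then choose $\Theta$ by Proposition~\ref{p:micro}.

Expand $P_t$ by \eqref{largest} to depth $l$. This time, split an interval of duration $s$ only if it contains a jump larger than $s^{1-\eps}$. Each split has total weight at most $Cs^\eps\le Ct^\eps$. By Proposition~\ref{p:near}(i), the trees that reach depth $l$ contribute at most $Ct^{l\eps-D}\le Ct^N$.

In all other trees the leaves are $P_s^{\,s^{1-\eps}}$, and Proposition~\ref{p:micro} applies to them. For small $t$, each splitting jump is larger than $\Theta$ times the duration of its interval. After multiplying all times by $\Theta$, the resulting integrals are therefore bounded by $CH_{\Theta t}^{n,\lambda}+Ct^N$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}\label{s:key}
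For finite measures on $G$, write $\beta\preceq_\eps\beta'$ if $\beta(E)\le\beta'(\{\dist(\cdot,E)\le\eps\})$ for all closed $E$. Tolerances add under transitivity. The relation is preserved by sums and by convolution on the left. Right multiplication by $g$ multiplies the tolerance by at most $\|\Ad g^{-1}\|\le C(1+\la g\ra)^C$.

A pair $(\beta,\beta')$ is \emph{flexible of dimension $j$ and range $L$} if there is a $j$-dimensional subalgebra $\fh$ such that
\[
\beta*[h]\preceq_{1/L}\beta'\qquad\text{for all }h\in\exp\fh\text{ with }\la h\ra\le L .
\]
This property is also preserved by convolution on the left. For a jump $z$ with $\alpha=\alpha(z)$, let $\mu_z\le\mu_z'\le\mu_z^T$ be the images under $u\mapsto z^u$ of the measure $u^{-1-\alpha}\rd u$ on $[1,2]$, $[\frac12,3]$ and $[T^{-1/\alpha},3]$, respectively.

The next lemma says that one more jump either raises the dimension or gains a factor $T$.

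\begin{lemma}\label{l:step}
There are $C_5,c_5>0$, depending only on $G$, with the following property. Let $(\beta,\beta')$ be flexible of dimension $j$ and range $L$. Let $\zeta$ be a finite measure such that $\la z^uy\ra\le\ell$ for $u\in[0,3]$ and $y\in\operatorname{supp}\zeta$. Suppose that $\ell,T\ge C_5$ and $L\ge(\ell T)^{C_5}$. Then $\beta*\mu_z*\zeta=\sum_i\beta_i+\beta_*$. The sum is finite, each $\beta_i$ belongs to a flexible pair $(\beta_i,\beta_i')$ of dimension $j+1$ and range $T^{c_5}$, and
\[
\sum_i\beta_i'\le C_5\,\beta'*\mu_z'*\zeta,\qquad\beta_*\preceq_{T^{C_5}}C_5T^{-1}\,\beta'*\mu_z^T*\zeta .
\]
\end{lemma}

\begin{proof}
The tolerances obtained below are at most half of those claimed. We can cut $\zeta$ into finitely many pieces of arbitrarily small diameter and use on each piece the decomposition for one of its points. So we assume $\zeta=[y]$.

Let $\fh$ be the subalgebra of the pair, and put $c(u)=z^uy$, $\xi=c^{-1}c'$ and $\fh_u=\Ad(c(u)^{-1})\fh$. Let $\Pi(u)$ be the orthogonal projection onto $\fh_u$. Put $\xi^\perp=(1-\Pi)\xi$ and $s=|\xi^\perp|$.

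Let $\mathbf v(u)$ be the image under $\Ad(c(u)^{-1})$ of a nonzero $j$-vector spanning $\fh$. Then $s=|\mathbf v\wedge\xi|/|\mathbf v|$. The coordinates of $\mathbf v$ and $\mathbf v\wedge\xi$ are polynomials in $u$ of bounded degree. Let $\mathcal Z$ be the set of real parts of the complex zeros of those that do not vanish identically. Put $r(u)=1\wedge\dist(u,\mathcal Z)$. Each of these polynomials satisfies $|f'|\le C|f|/r$. Since $\xi^\perp$ is the contraction of $\mathbf v\wedge\xi$ with $\mathbf v/|\mathbf v|^2$, we get
\begin{equation}\label{slow}
|\Pi'|\le C/r,\qquad|(\xi^\perp)'|\le Cs/r .
\end{equation}
Call $u\in[1,2]\setminus\mathcal Z$ \emph{good} if $s(u)r(u)>T$, and \emph{bad} otherwise.

\emph{Bad points.} We use coordinates transversal to a subalgebra $\mathfrak k$. By nilpotency, there is a chain $\mathfrak k=\mathfrak k_0\subset\dots\subset\mathfrak k_l=\fg$ in which each term is an ideal of codimension one in the next. Take unit vectors $e_i\in\mathfrak k_i$ orthogonal to $\mathfrak k_{i-1}$. Then $g=h\exp(t_1e_1)\cdots\exp(t_le_l)$ uniquely, with $h\in\exp\mathfrak k$. The map $\mathbf t(g)=(t_1,\dots,t_l)$ is invariant under left multiplication by $\exp\mathfrak k$. It is polynomial, with degree and coefficients bounded independently of $\mathfrak k$. Thus $2+|\mathbf t(g)|$ and $2+\inf_{h\in\exp\mathfrak k}\la hg\ra$ are bounded by fixed powers of each other.

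Let $u$ be bad. By \eqref{slow}, the integral of $s$ over $|u'-u|\le r(u)/2$ is at most $CT$. Multiplying $c(u')$ on the left by a suitable curve in $\exp\fh$ removes the component $\Pi\xi$ of its velocity. Hence $\dist(c(u),\exp(\fh)c(u'))\le CT$ on this interval.

Take $\mathfrak k=\fh_u$. The polynomial $u'\mapsto\mathbf t(c(u)^{-1}c(u'))$ is bounded by $T^C$ on the interval. Its degree is bounded, so it is bounded by $T^{C'}$ on the concentric interval enlarged $20T$ times. This larger interval contains the point
\[
\Psi(u)=\begin{cases}u_*+T(u-u_*)&\text{if }r(u)\le1/(2T),\\ T^{-1/\alpha}u&\text{otherwise},\end{cases}
\]
where $u_*$ is a nearest point of $\mathcal Z$. So there is $h\in\exp\fh$ with $\dist(c(u),hc(\Psi(u)))\le T^C$. Necessarily $\la h\ra\le2\ell+T^C\le L$. Flexibility gives
\[
\beta*[c(u)]\preceq_{T^C+1}\beta'*[c(\Psi(u))].
\]
The set $\mathcal Z$ has bounded cardinality. In both cases, the image of Lebesgue measure under $\Psi$ is therefore at most $CT^{-1}u^{-1-\alpha}\rd u$ on $[T^{-1/\alpha},3]$. Integration over any set of bad points gives the bound for $\beta_*$.

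\emph{Good points.} Partition $[1,2]\setminus\mathcal Z$ into intervals $J$ with $|J|\asymp T^{-1/2}r(u)$ for all $u\in3J$, where the tripled intervals $3J$ have bounded overlap. Only finitely many of them contain a good point. The others are assigned to $\beta_*$.

Let $u_0\in J$ be good, and put $e_0=\xi^\perp(u_0)/s(u_0)$. For $X\in\fh_{u_0}$, the curve $\Ad(c(u)^{-1}c(u_0))X$ lies in $\fh_u$ and has derivative $-[\xi,X]$ at $u_0$. Therefore $|(1-\Pi)[\xi,X]|\le|\Pi'||X|$. Since $[\Pi\xi,X]\in\fh_{u_0}$, it follows that
\[
|(1-\Pi(u_0))[e_0,X]|\le\frac{C|X|}{s(u_0)r(u_0)}\le\frac{C|X|}T .
\]
Thus $\fh_{u_0}\oplus\R e_0$ is closed under brackets up to an error $C/T$. The subalgebras form the zero set of an analytic function on the compact Grassmannian. By \L ojasiewicz's inequality \cite{BM}, there is a $(j+1)$-dimensional subalgebra $\fh'$ within distance $CT^{-c}$ of this subspace, where $0<c\le\frac12$ depends only on $G$.

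Let $X'\in\fh'$ satisfy $\la\exp X'\ra\le T^{c_5}$, so that $|X'|\le CT^{Cc_5}$. Write $X'=X+ae_0+O(T^{-c}|X'|)$ with $X\in\fh_{u_0}$, and put $\delta=a/s(u_0)$. For small $c_5$ we have $|\delta|\le|X'|r(u_0)/T\le|J|$.

For $u\in J$ and $\tau\in[0,1]$ put $u_\tau=u+\tau\delta$. Define $h_\tau\in\exp\fh$ by $h_0=e$ and
\[
h_\tau^{-1}\dot h_\tau=\Ad(c(u_\tau))\,\Pi(u_\tau)\big(X-\delta\xi\big).
\]
By \eqref{slow}, the left-invariant velocity of $h_\tau c(u_\tau)$ is
\[
\Pi(u_\tau)X+\delta\xi^\perp(u_\tau)=X'+O(T^{-c}|X'|).
\]
Differentiating $h_\tau c(u_\tau)\exp((1-\tau)X')$ gives
\[
\dist\big(c(u)\exp X',\,h_1c(u+\delta)\big)\le C(1+|X'|)^CT^{-c}\le\tfrac14T^{-c_5},
\]
provided that $c_5$ is small and $T$ is large. In particular $\la h_1\ra\le2\ell+T\le L$. Flexibility yields
\[
\beta*[c(u)]*[\exp X']\preceq_{T^{-c_5}/2}\beta'*[c(u+\delta)].
\]
Since $\delta$ does not depend on $u\in J$, integration shows that the measures $\int_J\beta*[c(u)]u^{-1-\alpha}\rd u$ and $\int_{3J}\beta'*[c(u)]\,\rd u$ form a flexible pair with subalgebra $\fh'$. The bounded overlap completes the proof.
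\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
For a block $I$ of consecutive indices, let $\mu_I$ be the ordered convolution of the measures $\mu_{z_i}*[y_i]$, $i\in I$. Define $\mu_I'$ and $\mu_I^T$ in the same way. Put $k_0=0$ and $k_{j+1}=N(k_j+1)$. We prove the following claim by induction on $j$.

\emph{If $I=(i_0,i_1]$ has $k_j$ elements, then $\mu_I=\sum_i\beta_i+\beta_*$, where}
\begin{itemize}
\item \emph{the $\beta_i$ belong to flexible pairs of dimension $j$ and range $T_{i_1}^{c_5}$, with $\sum_i\beta_i'\le C\mu_I'$;}
\item \emph{$0\le\beta_*\le\sum_{l\in I}\chi_l*\mu_{(l,i_1]}$, with $\chi_l\preceq_{T_l^{C_5+1}}CT_l^{-N}\mu_{(i_0,l]}^{T_l}$.}
\end{itemize}
Here we set $T_0=L_1^K$. For $j=0$, use the pair $([e],[e])$ and $\fh=0$.

For the inductive step, divide $I$ into $N$ consecutive groups. The $a$th group consists of a block $I_a$ of $k_j$ indices, followed by one index $l_a$. Apply the claim to each $I_a$. Let $\sigma_a$ be the sum of its flexible parts, convolved on the right with $\mu_{z_{l_a}}*[y_{l_a}]$. By telescoping, $\mu_I-\sigma_1*\dots*\sigma_N$ has the form required of $\beta_*$.

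Put $T=T_{i_1}$ and $\zeta_{N+1}=[e]$. For $a=N,\dots,1$, apply Lemma~\ref{l:step} to each flexible part of $I_a$, with $z=z_{l_a}$ and $\zeta=[y_{l_a}]*\zeta_{a+1}$. We may take $\ell=2L_{l_a}$. The available range is $L_{l_a}^{Kc_5}$, and $T\le L_{l_a}$, so the hypotheses hold if $Kc_5\ge3C_5$. We obtain
\[
\sigma_a*\zeta_{a+1}=(\text{flexible parts of dimension }j+1)+\zeta_a,\qquad\zeta_a\preceq_{T^{C_5}}CT^{-1}\mu^T_{I_a\cup\{l_a\}}*\zeta_{a+1}.
\]
Convolve the new flexible parts on the left with $\sigma_1*\dots*\sigma_{a-1}$. They remain flexible, and their companions sum to at most $C\mu_I'$. What is left of $\sigma_1*\dots*\sigma_N$ is $\zeta_1$. Chaining the $N$ relations gives $\zeta_1\preceq_{NT^{C_5}}CT^{-N}\mu_I^T$. This proves the claim.

Take $n=k_{\dim G+1}$. No subalgebra has dimension $\dim G+1$, so only $\beta_*$ remains. The measure $\mu_{(l,n]}$ is supported in $\{\la g\ra\le2L_{l+1}\}$. For large $K$, convolution with it multiplies the tolerance by at most $T_l$. Taking also $K\ge C_5+2$ gives the proposition.
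\end{proof}

\subsection{Proof of Theorems~\ref{t:jump} and~\ref{t:analytic}}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:jump}]
By Lemma~\ref{l:balls} and compactness, any two points are joined by a word with boundedly many short letters. Each letter is a difference of two jumps with $\frac14\le|\sigma|\le\frac34$. The ball $B(x,s)$ contains a Riemannian ball of radius $cs^W$. Varying the jumps and the intermediate points by $c\,t^W$ therefore gives $H_t^{n_0,\lambda}\ge c_\lambda t^{N_0}$, with $n_0$ and $N_0$ independent of $\lambda$.

Run the proof of Theorem~\ref{t:main} with $N=N_0$, $n\ge n_0$ and $\Theta=1$. The remainder is absorbed, and $p_t\asymp H_t^{n,\lambda}$ almost everywhere for every small $\lambda$.

To pass to all points, replace $U_s(x,y)$ by $(1-d_s(x,y))_+$, normalized in $y$. This kernel is continuous and lies between $cU_{s/4}$ and $CU_s$. The resulting version of \eqref{H} is continuous by dominated convergence: the integrands are at most $Ct^{-D}$, and the parameter measure is finite by Theorem~\ref{t:lower}. It is thus comparable to $p_t$ everywhere, and $H_t^{n,\lambda}$ lies between two such versions. Finally, $p_{2t}$ is the heat kernel for the coefficient $2b$.
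\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic}]
In \eqref{H} replace the balls by the sets $x\cdot\delta_s(E)$, where $E$ is a small cube centred at $e$. Replace $\rd x$ by an analytic density, and replace $V(x,s)$ by
\[
\sum|\det(Z_1,\dots,Z_{\dim M})(x)|\,s^{w(Z_1)+\dots+w(Z_{\dim M})}.
\]
The sum runs over tuples of brackets $Z_i$ of the fields with weights $w(Z_i)\le W$. It is comparable to $V(x,s)$ by \cite[Theorem 1]{NSW}. By Lemma~\ref{l:balls}(ii) and Theorem~\ref{t:jump}, the new kernel is comparable to $p_t(x,y)$ at every point.

The weights are rational, and only analytic flows for bounded times occur. So, for fixed $x,y$, the new kernel is the finite volume of a globally subanalytic set depending on the parameter $t$. By the theorem of Comte, Lion and Rolin \cite{CLR}, such a volume is a polynomial in globally subanalytic functions of $t$ and their logarithms. Near $t=0$ these functions have convergent Puiseux expansions. The kernel is positive, so it is asymptotic to $c\,t^\beta|\log t|^j$ with $c>0$, $\beta\in\mathbb Q$ and $j\in\mathbb N_0$. The exponents do not depend on $b$, because $p_t\asymp p_t'$.
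\end{proof}

\end{document}
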